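\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\app}{\mathrm{app}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\kk}{\langle k\rangle}
\newcommand{\eeqlabel}[1]{\label{#1}}

\begin{document}

\title{Generic failure and sharp life span of Prandtl's expansion\\ for smooth initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Prandtl's expansion describes the inviscid limit of the Navier--Stokes equations when the data are analytic. We prove that it is false for generic $C^\infty$ data, in every smooth bounded planar domain. The data do not depend on the viscosity $\nu$, there is no force, and no spectral assumption is made. The error, predicted to be $O(\sqrt\nu)$ in $L^\infty$, exceeds a negative power of $|\log\nu|$ along a sequence $\nu\to0$. We also find when the breakdown occurs: the expansion holds for every smooth datum up to times of order $\nu|\log\nu|^4$, and generically on no longer time scale. For data which vanish on the boundary, the life span is $\nu^{1/3}|\log\nu|^{4/3}$ and the generic error is at least $\nu^{1/3}$, up to logarithms.
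\end{abstract}

\section{Introduction}

Let $\Omega\subset\RR^2$ be a smooth bounded domain. We study the limit $\nu\to0$ in the Navier--Stokes equations
\begin{equation}\label{NS}
\partial_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu,\qquad
\nabla\cdot u^\nu=0,\qquad u^\nu|_{\partial\Omega}=0,\qquad u^\nu(0)=u_\ini .
\end{equation}
Near the boundary, $d$ is the distance to $\partial\Omega$, $s$ is the arclength, $n=\nabla d$, and $(\tau,n)$ is a direct orthonormal frame. The formal limit of \eqref{NS} is the Euler system
\begin{equation}\label{Euler}
\partial_tu^0+u^0\cdot\nabla u^0+\nabla p^0=0,\qquad \nabla\cdot u^0=0,\qquad
u^0\cdot n|_{\partial\Omega}=0,\qquad u^0(0)=u_\ini .
\end{equation}
According to Prandtl, the slip of $u^0$ is corrected in a layer of width $\sqrt\nu$:
\begin{equation}\label{Ansatz}
u^\nu=u^0+u_P\Bigl(t,s,\frac d{\sqrt\nu}\Bigr)\tau+O(\sqrt\nu)_{L^\infty}.
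\end{equation}
Whatever the profile $u_P$ may be, \eqref{Ansatz} on $[0,T]$ implies that
\begin{equation}\label{defN}
\cN^\nu(u_\ini,T):=\sup_{0<t\le T}\|u^\nu(t)\cdot n\|_{L^\infty(d\le\sqrt\nu)}
\end{equation}
is $O(\sqrt\nu)$. In this paper we decide whether, and for how long, \eqref{Ansatz} holds for a typical smooth datum.

The Prandtl equation is well posed in Sobolev spaces for monotonic data \cite{OS,AWXY,MW} and ill posed in general \cite{GVD}. The expansion itself has been justified for analytic data \cite{SC}, for vorticities supported away from the wall \cite{Mae}, and near concave layers in Gevrey classes \cite{GMM1,GMM2}. In Sobolev spaces, the negative results rest on two mechanisms.
\begin{itemize}
\item If the profile is unstable for the Euler equations, Grenier \cite{Gr} showed that perturbations of size $\nu^N$ grow to the size $\nu^{1/4}$. Allowing a force of size $\nu^N$, Grenier and Nguyen \cite{GN1} reached order one.
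\item Profiles which are stable for the Euler equations still carry the slower Tollmien--Schlichting waves \cite{GGN}. Under a spectral assumption and with a force of size $\nu^N$, Grenier and Nguyen \cite{GN2} obtained an error $\nu^{1/4+\epsilon}$ near monotonic shear layers. Their paper is our starting point. Bian and Grenier \cite{BG} obtained the same error, again with a force, near general Prandtl layers with nonzero wall shear.
\end{itemize}
In all these results the datum or the force is chosen in terms of $\nu$. Here we consider the Cauchy problem \eqref{NS} with a fixed datum. For data which may slip on the wall, our results are roughly as follows.
\begin{itemize}
\item For every smooth datum, \eqref{Ansatz} holds up to times of order $\nu|\log\nu|^4$.
\item For a generic smooth datum, \eqref{Ansatz} fails on any longer time scale, with an error which is not $O(\nu^\theta)$ for any $\theta>0$.
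\end{itemize}

The time scale is given by the $e^N$ rule of transition prediction. At time $t$ the layer has Reynolds number $R=\sqrt{t/\nu}$, and Tollmien--Schlichting waves should have been amplified by $e^{c\sqrt R}$. A smooth datum may contain them with amplitude $\nu^N$. They therefore emerge when $\sqrt R\sim N|\log\nu|$. At that moment the weakly nonlinear amplitude, a negative power of $R$, is only logarithmically small.

Three steps are needed to turn this into a proof. First, the waves must be excited by the initial datum, through a phase in which they are damped and the layer is far from stationary. This is a receptivity problem, of the kind studied by matched asymptotics in \cite{Gold}. We solve it without computing an eigenvalue: for suitable complex parameters the linearized equation obeys a maximum principle, and the Phragm\'en--Lindel\"of principle then forces growth at physical parameters. Second, we prove a matching upper bound $e^{C\sqrt R}$, uniform in the wave number. For our profiles it replaces the spectral assumption of \cite{GN2}. Third, since $c\ne C$, we modify the scheme of \cite{Gr} so that it needs no most unstable mode.

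We do not prove that the error reaches order one, and our results say nothing on the inviscid limit in $L^2$. The passage from $\nu^{1/4}$ to a logarithm comes from the low Reynolds number of the young layer. In terms of $R$, the instability is still weakly nonlinear.

Section \ref{sec-lin} treats the linearized equation over a flat wall. Section \ref{sec-app} proves that the expansion holds for short times, and Section \ref{sec-nl} that it then fails.

\subsection{Boundary layer profiles}

Let $X_0$ be the Fr\'echet space of divergence free fields in $C^\infty(\overline\Omega)$ which are tangent to $\partial\Omega$, and let $X_1$ be the subspace of those which vanish on $\partial\Omega$. We fix $m\in\{0,1\}$. For $u_\ini\in X_m$, we define $V$ by
$$u^0\cdot\tau=t^mV(s)+O(t^{m+1})\quad\hbox{on }\partial\Omega .$$
For short times the layer has the profile $V(s)U(t,y)$, where
$$U=\operatorname{erf}\frac y{2\sqrt t}\quad(m=0),\qquad
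U=\int_0^t\operatorname{erf}\frac y{2\sqrt{t'}}\,dt'\quad(m=1).$$
Primes on functions denote $y$ derivatives. In both cases $t^{-m}U$ is an increasing, concave function of $y/\sqrt t$, so the layer is stable in Rayleigh's sense. The function
$$\rho=-U''$$
is a positive solution of the heat equation. For $1\le t\le2$ we have $U\asymp\min(y,1)$ and $|\rho'|\le C(y+1/y)\rho$, and $t^m-U$ has Gaussian decay with all its derivatives. We set
$$T_\nu=\bigl(\nu|\log\nu|^4\bigr)^{1/(2m+1)}.$$

\subsection{Main results}

In the first two theorems, $\kappa$ is an absolute constant.

\begin{theorem}[Generic failure]\label{th-gen}
Let $M_\nu\to\infty$ as $\nu\to0$, arbitrarily slowly. There is a dense $G_\delta$ subset of $X_m$ whose elements satisfy, along a sequence $\nu\to0$,
$$\cN^\nu(u_\ini,M_\nu T_\nu)>T_\nu^m|\log\nu|^{-\kappa}.$$
\end{theorem}

Taking $M_\nu=|\log\nu|$, we see that for generic data \eqref{Ansatz} is false on every interval $[0,T]$, for every choice of $u_P$. In $X_0$ it remains false with any remainder $O(\nu^\theta)$, $\theta>0$. In $X_1$ it remains false for $\theta>1/3$. In both cases the error equals the amplitude of the layer, up to logarithms. Theorem \ref{th-gen} follows from an instability result which holds near every datum that creates a layer.

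\begin{theorem}[Instability]\label{th-inst}
Let $u_\ini\in X_m$ with $V\not\equiv0$, and let $N\ge1$. There exist $M>0$, a sequence $\nu\to0$ and data $u_\ini^\nu\in X_m$ such that
$$\|u_\ini^\nu-u_\ini\|_{C^N}\le\nu^N,\qquad
\cN^\nu(u_\ini^\nu,MT_\nu)>T_\nu^m|\log\nu|^{-\kappa}.$$
\end{theorem}

The time scale cannot be shortened. Let $\chi_0(d)$ be a fixed cutoff, equal to $1$ near $\partial\Omega$ and supported in a collar.

\begin{theorem}[Validity]\label{th-val}
Let $u_\ini\in X_m$ and $M>0$. For small $\nu$,
$$\sup_{0<t\le MT_\nu}\Bigl\|u^\nu-u^0-\chi_0V(s)\Bigl(U\Bigl(t,\frac d{\sqrt\nu}\Bigr)-t^m\Bigr)\tau\Bigr\|_{L^\infty}\le CT_\nu^{m+1}=o(\sqrt\nu).$$
\end{theorem}

\subsection{Boundary layer norms}\label{sec-norms}

Rescaling time and velocity, we assume that $\max|V|=1$ unless $V\equiv0$. Given a time $T$ and a Reynolds number $R$, we put
\begin{equation}\label{scal}
\ell=T^{m+1}/R,\qquad \nu=\ell^2/T=T^{2m+1}/R^2 .
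\end{equation}
In \emph{scaled variables}, the units of time, length and velocity are $T$, $\ell$ and $T^m/R$. The viscosity becomes $1$, the domain becomes $\Omega/\ell$, and $0\le t\le1$. The distance $d$ is scaled, but $s$ remains the arclength of $\partial\Omega$. We work in the regime
\begin{equation}\label{regime}
R\to\infty,\qquad T\le2e^{-\sqrt R/M},
\end{equation}
with $M\ge1$ fixed. Powers of $R$ are then negligible against powers of $T$. In Sections \ref{sec-app} and \ref{sec-nl}, constants $C$ may depend on $\Omega$, $u_\ini$, $M$ and on the orders of the expansions. The notation $X\lesssim Y$ means that $X\le R^{p}Y$ for large $R$, with an \emph{absolute} exponent $p$.

With the constant $K$ of Theorem \ref{th-up} below, let
$$I=\lceil K\sqrt R\rceil,\qquad \Gamma(t)=I\,t^{1/4},\qquad\hbox{so that}\quad e^{\Gamma(1)}\le CT^{-KM}.$$
To each trajectory $x_*(t)$ of the scaled Euler flow we attach the weight
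$$\mu(t,x)=\bigl(1+\Lambda^{-2}|x-x_*(t)|^2\bigr)^{-1/4}.$$
Here $\Lambda\ge R$ is an absolute power of $R$, chosen in Proposition \ref{pr-lin}. The scaled field $u^0$ has Lipschitz constant $O(T)$, so that
\begin{equation}\label{mu}
|\nabla\mu|\le\mu/\Lambda,\qquad |(\partial_t+u^0\cdot\nabla)\mu|\le C\mu .
\end{equation}
For $\iota\in\{0,1\}$ and $t\le1$ we define
$$\|w\|_{\iota,t}=\sup_\mu\Bigl(\|e^{-\iota\Gamma}\mu w\|_{L^\infty(0,t;H^1)}+\|e^{-\iota\Gamma}\mu w\|_{L^2(0,t;H^2)}\Bigr).$$
These norms control the $H^1$ norm on every unit ball. Sobolev's inequality on unit balls therefore gives
\begin{equation}\label{bil}
\|e^{-(\iota+\iota')\Gamma}\mu\,\tilde w\cdot\nabla w\|_{L^2(0,t;L^2)}\le C\|\tilde w\|_{\iota,t}\|w\|_{\iota',t}.
\end{equation}
On the other hand, the weights are almost square integrable along the wall:
\begin{equation}\label{muint}
\int_{\{d=y\}}\mu^2\le C\Lambda|\log\ell|\qquad\hbox{in the collar.}
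\end{equation}

\section{Linear instability}\label{sec-lin}

In this section all constants are absolute. We linearize the equations with viscosity $1$ around $(vU(t,y),0)$ in $\{y>0\}$, where $v\in\RR$. For a wave number $k>0$, the velocity is $w=(\psi',-ik\psi)$ and the vorticity is $\omega=\Delta_k\psi$, with $\Delta_k=\partial_y^2-k^2$. Let $G$ be the inverse of $-\Delta_k$ with Dirichlet condition. Then $\psi=-G\omega$, and the problem reads
\begin{equation}\label{OS}
\cL\omega:=(\partial_t-\Delta_k+\zeta U)\omega-\zeta\rho\,G\omega=0,\qquad
\int_0^\infty e^{-ky}\omega\,dy=0,\qquad \zeta=ikv .
\end{equation}
The integral equals $-\psi'(0)$, and we call it the slip of $\omega$.

\begin{theorem}\label{th-up}
There are $C,K$ such that for $R\ge1$, $|v|\le R$, $k>0$ and $0\le t'\le t\le1$, solutions of \eqref{OS} satisfy
$$\|w(t)\|_{L^2}\le CR^C\exp\bigl(K\sqrt R\,(t^{1/4}-t'^{1/4})\bigr)\|w(t')\|_{L^2}.$$
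\end{theorem}

\begin{theorem}\label{th-low}
There are $c_0>0$, a sequence $R\to\infty$ and wave numbers $k\asymp R^{-1/4}$ with the following property. The solution of \eqref{OS} with $v=R$ and initial stream function
$\psi_\ini(y)=\int_0^ye^{-k(y-y')}y'e^{-y'^2}dy'$ satisfies
$$\Bigl|\int_0^\infty e^{-y}(\psi'+k\psi)(1,y)\,dy\Bigr|\ge e^{c_0\sqrt R}.$$
\end{theorem}

\subsection{Linear estimates}

The energy inequality reads
\begin{equation}\label{energy}
\frac12\frac d{dt}\|w\|_{L^2}^2+\|\omega\|_{L^2}^2\le|v|\int U'|w_1||w_2|,\qquad \|\omega\|_{L^2}\ge k\|w\|_{L^2}.
\end{equation}
For $1\le t\le2$, Hardy's inequality bounds the right-hand side by $C|v|\min(1,k)\|w\|_{L^2}^2$.

As in \cite{GMM2}, we exploit concavity by changing the boundary condition. Write $|\theta|_\rho^2=\int\rho|\theta|^2$ and $|\theta|_*^2=\int e^{-y}|\theta|^2$, so that $|\theta|_\rho\le C|\theta|_*$ for $1\le t\le2$. Since $\rho$ solves the heat equation,
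\begin{equation}\label{Ltheta}
\cL(\rho\theta)=\rho\Bigl(\partial_t\theta-\Delta_k\theta-2\frac{\rho'}\rho\theta'+\zeta\cT\theta\Bigr),\qquad \cT\theta=U\theta-G(\rho\theta).
\end{equation}
If $\omega=\rho\theta$ vanishes at $y=0$ and $\cL\omega=\rho f$, then
\begin{equation}\label{entropy}
\frac d{dt}|\theta|_\rho+k^2|\theta|_\rho\le|f|_\rho .
\end{equation}
To see this, multiply by $\bar\omega/(\rho+\eta)$ with $\eta>0$. As $\rho+\eta$ solves the heat equation, $\partial_t-\partial_y^2$ contributes $\frac12\frac d{dt}\int|\omega|^2/(\rho+\eta)$ plus a nonnegative term. Then let $\eta\to0$, and use $\Re\bigl(\zeta\int\bar\omega\,G\omega\bigr)=0$.

We also use a known property of $A_0(z)=\int_{e^{i\pi/6}z}^\infty\operatorname{Ai}$, see \cite{Rom} and \cite[Lemmas 8.1, 8.2]{CLWZ}. In the half plane $\Im z\le0$, the function $A_0$ has no zero, and
\begin{equation}\label{Airy}
|A_0'/A_0|\le C(1+|z|^{1/2}),\qquad \Re(A_0'/A_0)\le-c(1+|z|^{1/2}).
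\end{equation}

\begin{lemma}\label{lem-win}
There is $K_0$ such that for $R\ge1$, $|v|\le R$ and $1\le t_0\le t_1\le\min(2,t_0+R^{-5/12})$,
$$\|w(t_1)\|_{L^2}\le CR^Ce^{K_0\sqrt R(t_1-t_0)}\|w(t_0)\|_{L^2}.$$
\end{lemma}

\begin{proof}
By conjugation and by \eqref{energy}, we may assume that $v>0$ and $R^{-1}\le k\le C\sqrt R$. Let $\gamma=K_0\sqrt R$ and $\gamma'=\gamma+k^2$. Since $|\zeta|\le R\sqrt{\gamma'}$,
\begin{equation}\label{zeta}
|\zeta|^{1/3}/\gamma'\le K_0^{-5/6}R^{-1/12},\qquad |\zeta|^{2/3}/\gamma'\le K_0^{-2/3}R^{1/3}.
\end{equation}
We denote by $\|\cdot\|_\gamma$ the norm of $L^2(e^{-2\gamma(t-t_0)}dt)$, and by a hat the Laplace transform on the line $\Re\lambda=\gamma$. Let $g(t)$ be supported in $[t_0,t_1]$, with $\|g\|_\gamma=1$. We construct a solution $\omega_1+\omega_2+\rho\theta$ of $\cL\omega=0$ on $[t_0,t_1]$, with zero initial value, whose slip is close to $g$.

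\emph{Step 1: the viscous sublayer.} Put $a=U'(t_0,0)$ and $\delta=(|\zeta|^{1/3}+|\lambda+k^2|^{1/2})^{-1}$. Let
$$S(y)=\frac{A_0(z+|a\zeta|^{1/3}y)}{A_0(z)},\qquad z=-i|a\zeta|^{-2/3}(\lambda+k^2).$$
By \eqref{Airy}, $|S|\le e^{-cy/\delta}$ and $|S'|\le C\delta^{-1}e^{-cy/\delta}$. Since $k\delta\le1$,
$$\Bigl|\int e^{-ky}S'\Bigr|=\Bigl|1-k\int e^{-ky}S\Bigr|\ge\frac c{k\delta+c}\ge c'.$$
Hence a multiple $W$ of $S'$, holomorphic in $\Re\lambda>0$, satisfies
$$(\lambda-\Delta_k+\zeta ay)W=0,\qquad \int e^{-ky}W=1,\qquad |W|\le C\delta^{-1}e^{-cy/\delta}.$$
Define $\hat\omega_1=\hat gW$. Then $\omega_1$ vanishes for $t<t_0$ and has slip $g$. As $|W|\le Cy^{-1}e^{-c|\zeta|^{1/3}y}$ uniformly in $\lambda$, Minkowski's inequality gives
$\|\int y^j|\omega_1|\,dy\|_\gamma\le C|\zeta|^{-j/3}$ for $j=1,2,3$.

\emph{Step 2: the error of freezing.} Solve
$$(\partial_t-\Delta_k+\zeta U)\omega_2=-\zeta(U-ay)\omega_1$$
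with zero initial and boundary values. We have $|U-ay|\le C(R^{-5/12}y+y^2)$. Integrating the inequality satisfied by $|\omega_2|$ against $y^j$, $j=0,1$, we get
$$\Bigl\|\int y^j|\omega_2|\Bigr\|_\gamma\le\frac C{\gamma'}\bigl(R^{-5/12}|\zeta|^{(2-j)/3}+|\zeta|^{(1-j)/3}\bigr).$$
For $j=0$, this and \eqref{zeta} show that the slip of $\omega_2$ is $O(K_0^{-2/3})$. For $j=1$ the bound is $CR^{-1/2}$. With \eqref{green1}, it follows that
\begin{equation}\label{defB}
\bigl\||\zeta G\omega_2|_*\bigr\|_\gamma\le CB,\qquad B:=\sqrt{\kk R},\qquad \kk=1+k.
\end{equation}

\emph{Step 3: the main layer.} Solve $\cL(\rho\theta)=\zeta\rho\,G(\omega_1+\omega_2)$, with zero initial and boundary values for $\rho\theta$. We compare $\theta$ with a quasi-steady approximation. Put $\eps=\delta^{-2}/|\zeta|$, so that
$$\eps\ge|\zeta|^{-1/3},\qquad \max(|\lambda|,\gamma')\le|\zeta|\eps,\qquad |\zeta|\eps^{1/2}\delta=|\zeta|^{1/2}.$$
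Let $h$ be given by Lemma \ref{lem-ray} for this $\eps$, at time $t_0$. Let $b=\int yW=O(\delta)$, and define $\theta_0$ for $t\in\RR$ by $\hat\theta_0=\hat g\,b\,h$. By \eqref{green2}, $|GW-be^{-ky}|_*\le C\delta^{3/2}\le C|\zeta|^{-1/2}$. Lemma \ref{lem-ray} and Plancherel's theorem now show that the four functions
$$\partial_t\theta_0,\qquad \gamma'\theta_0,\qquad |\Delta_k\theta_0|+(y+1/y)|\theta_0'|,\qquad \zeta\bigl(\cT(t_0)\theta_0-G\omega_1\bigr)$$
are $O(B)$ in the norm $\||\cdot|_*\|_\gamma$, and that $\zeta\theta_0$ is $O(B|\zeta|^{1/3})$. The first two bounds give $|\theta_0(t_0)|_*\le CB\gamma'^{-1/2}$. Moreover $|(\cT(t)-\cT(t_0))\theta_0|_*\le CR^{-5/12}|\theta_0|_*$ on $[t_0,t_1]$. We apply \eqref{entropy} to $\theta-\theta_0$, and use \eqref{Ltheta}, \eqref{defB} and \eqref{zeta}:
$$\bigl\||\theta|_\rho\bigr\|_\gamma\le\frac{CB}{\gamma'}\bigl(1+R^{-5/12}|\zeta|^{1/3}\bigr)\le CK_0^{-5/6}\kk^{1/2}.$$
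Since $|e^{-ky}|_\rho\le C\kk^{-1/2}$, the slip of $\rho\theta$ is $O(K_0^{-5/6})$.

\emph{Step 4: conclusion.} For large $K_0$, the map from $g$ to the total slip is within $1/2$ of the identity. Thus $\cL\omega=0$ can be solved with any prescribed slip, and the velocity is bounded in $\|\cdot\|_\gamma$ by $CR^C$ times the slip.

Let $\omega$ solve \eqref{OS}. By \eqref{energy} we may assume that $t_1\ge t_0+1/R$. Let $\chi(t)$ increase from $0$ to $1$ on $[t_0,t_0+1/R]$. Then $f=\cL(\chi\omega)$ has norm at most $CR\|w(t_0)\|_{L^2}$ in $L^2_{t,y}$. To solve $\cL\tilde\omega=f$, we first invert $\partial_t-\Delta_k+\zeta U$ with Dirichlet condition. We then correct the nonlocal term by \eqref{entropy}, and finally remove the slip. Each step loses at most a power of $R$.

The velocity so obtained lies in $L^2_{t,y}$, and solves the no-slip problem against test functions which vanish on the wall. By duality it equals $\chi w$. Hence $\|\,\|w\|_{L^2}\|_\gamma\le CR^C\|w(t_0)\|_{L^2}$, and \eqref{energy} gives the bound at time $t_1$.
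\end{proof}

\begin{proof}[Proof of Theorem \ref{th-up}]
On a window of length $R^{-5/12}$, the factor $CR^C\le e^{C'R^{1/12}}$ can be absorbed in the exponential. So Lemma \ref{lem-win} holds for all $1\le t_0\le t_1\le2$, with a larger $K_0$. By scaling it applies on each dyadic interval $[t_j,2t_j]\subset[R^{-2},1]$, with Reynolds number $R_j=R\sqrt{t_j}$. The growth rate there is $K_0\sqrt R\,t_j^{-3/4}$. On a complete dyadic interval the factor $CR_j^C\le e^{C'\sqrt{R_j}}$ is absorbed as well, and at most two intervals are incomplete. For $t\le2R^{-2}$ we use \eqref{energy} and $U'\le Ct^{-1/2}$.
\end{proof}

\subsection{Growing solutions}

We factor $\Delta_k=(\partial_y-k)(\partial_y+k)$, as Ukai \cite{Ukai} did for the Stokes system. Consider
\begin{equation}\label{phi}
\partial_t\phi-\phi''+\zeta U\phi=\zeta N\phi,\qquad \phi(t,0)=0,\qquad \phi(0,y)=ye^{-y^2},
\end{equation}
where
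$$N\phi=U'\Psi-2k\int_y^\infty e^{k(y-y')}U'\Psi\,dy',\qquad \Psi=\int_0^ye^{-k(y-y')}\phi\,dy'.$$
We have $\phi=\Psi'+k\Psi$ and $(\partial_y-k)N\phi=U''\Psi+U'\phi$. Applying $\partial_y-k$ to \eqref{phi}, we see that for $k>0$ and $\zeta=ikv$, the function $\psi=e^{-k^2t}\Psi$ is the solution of \eqref{OS} with datum $\psi_\ini$.

Now let $\zeta$ and $k$ be complex. The operator $N$ is bounded on $L^1$, uniformly for $t\le2$ and bounded $k$. Hence
$$F(\zeta,k)=\int_0^\infty e^{-y}\phi(1,y)\,dy$$
is entire, and $|F|\le e^{C|\zeta|}$ for $|k|\le1$.

If $\zeta>0$ and $k=-\beta\le0$, then $N$ preserves positivity. So \eqref{phi} obeys the comparison principle, and $\phi\ge0$. For a bounded smooth function $q(t,y)$,
\begin{equation}\label{dual}
\frac d{dt}\int q\phi=\int\phi\,\cA q-q(t,0)\phi'(t,0),\qquad \cA q=\partial_tq+q''+\zeta(N^*q-Uq),
\end{equation}
where $\phi'(t,0)\ge0$ and
$$N^*q(y)=\int_y^\infty e^{\beta(y'-y)}U'(y')\Bigl(q(y')+2\beta\int_0^{y'}e^{\beta(y'-y'')}q(y'')\,dy''\Bigr)dy'.$$
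We write $U_\eps=U+\eps$. Our test functions rely on the identity
\begin{equation}\label{ident}
\int_y^\infty U'U_\eps^{-2}\,dy'-U_\eps^{-1}=-(t^m+\eps)^{-1}.
\end{equation}

\begin{lemma}\label{lem-crude}
For $\zeta>0$, $0\le\beta\le1$ and $t\le1$,
$$\|\phi(t)\|_{L^1}\le\exp\bigl(C\zeta\beta t^{m+3/2}+C(\zeta t^{m+1})^{2/3}\bigr).$$
\end{lemma}

\begin{proof}
By scaling and summation over dyadic intervals, it suffices to show that the $L^1$ norm of a nonnegative solution grows at most by $\exp(C\zeta\beta+C\zeta^{2/3})$ on $[1,2]$. Let $\eps=C_1\beta+\zeta^{-1/3}$. If $\eps>1$, the bound $e^{C\zeta}$ is enough. Otherwise take $q=U_\eps^{-2}$. By \eqref{ident}, $N^*q-U_\eps q\le-1/3+C\beta/\eps\le0$ for large $C_1$. Thus $\cA q\le(\zeta\eps+C\eps^{-2})q$. We conclude by \eqref{dual} and $1/9\le q\le\eps^{-2}$.
\end{proof}

We restrict $F$ to a complex curve. For large $\Phi$, let
$$\zeta=\Phi^{3/2}z,\qquad k=-\Phi^{-1/2}z^{-2}.$$
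The comparison principle applies for $z>0$. The points $z=i\xi$, $\xi>0$, are physical, with
\begin{equation}\label{phys}
k=\Phi^{-1/2}\xi^{-2},\qquad v=\Phi^2\xi^3 .
\end{equation}
Write $a=U'(t,0)=a_mt^{m-1/2}$. We consider the subharmonic function
$$H_\Phi(z)=\frac1\Phi\log|F|-\Re\frac1{(m+\frac32)a_mz},$$
which satisfies $H_\Phi(\bar z)=H_\Phi(z)$.

\begin{lemma}\label{lem-two}
There are $c,C,z_*>0$ such that, as $\Phi\to\infty$, locally uniformly in $z\in(0,z_*]$,
$$-Cz^{3/2}-o(1)\le H_\Phi(z)\le-cz^{3/2}+o(1).$$
\end{lemma}

\begin{proof}
Define
$$\lambda=\frac{\zeta\beta t^{2m}}a=\frac{\Phi\,t^{m+1/2}}{a_mz},\qquad \delta=\lambda^{-1/2},\qquad
\sigma=\zeta a\delta^3=(a_mz)^{5/2}t^{-5/4-m/2}.$$
Then $\Phi H_\Phi=\log F-\int_0^1\lambda\,dt$. Let $\sigma_0$ be a small absolute constant, and define $t_1$ by $\sigma(t_1)=\sigma_0$. As $z\to0$, we have $t_1\to0$ and
\begin{equation}\label{sizes}
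\int_{t_1}^1\lambda\sigma\,dt\asymp\Phi z^{3/2},\qquad D:=t_1\lambda(t_1)=C\Phi z^{3/2}t_1^{1/4+m/2}\ll\Phi z^{3/2}.
\end{equation}

We fix $z$ and let $\Phi\to\infty$. On $[t_1,1]$, for $\alpha\in\{\frac12,2\}$, we use the test function
$$q=U_\eps^{-2}-p-E,\qquad E=\alpha\eps^{-2}e^{-y/(\alpha\delta)},$$
where
$$\vartheta=1-\alpha^3\sigma,\qquad \eps=\frac{\vartheta\lambda}\zeta,\qquad p=\frac1{t^{2m}\vartheta}\Bigl(1-\frac{\alpha^2\sigma}\vartheta\Bigr).$$
Here $\beta,\delta,\eps$ are of order $\Phi^{-1/2}$, and $a\delta/\eps=\sigma/\vartheta$. By concavity $U_\eps\le\eps(1+2\sigma y/\delta)$, so that $(1+y/\delta)^2E\le CU_\eps^{-2}$.

For fixed $y>0$ we have $\int_0^yU_\eps^{-2}\sim(a\eps)^{-1}$ and $\int_0^yE\sim\alpha^2\delta\eps^{-2}$. Hence $\beta\int_0^yq\to p$. By dominated convergence, uniformly in $y$,
$$N^*q=\int_y^\infty U'q\,dy'+2p(t^m-U)+o(1).$$
With \eqref{ident} and $0\le\int_y^\infty U'E\le2a\delta E$, this becomes
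$$\zeta(N^*q-U_\eps q)=\zeta\bigl(pt^m-t^{-m}+o(1)\bigr)+\lambda E\bigl(\vartheta+O(\sigma(1+y/\delta))\bigr).$$
For large $\Phi$ we also have
$$\partial_tq+q''=-\alpha^{-2}\lambda E+O(\lambda\sigma^2U_\eps^{-2}).$$
The constants in both $O$ terms are absolute. The numbers $\vartheta-\alpha^{-2}$ and
$$pt^{2m}-1=(\alpha^3-\alpha^2)\sigma+O(\sigma^2)$$
have the sign of $\alpha-1$. Using $C\sigma y/\delta\le\frac18+C'\sigma^2y^2/\delta^2$, we obtain, with $c_z>0$,
$$\operatorname{sign}(\alpha-1)\,(\cA q-\lambda\vartheta q)\ge c_z\zeta+\tfrac12\lambda E-C\lambda\sigma^2(q+p+E)\ge-C\lambda\sigma^2q .$$
The last step uses $\lambda=o(\zeta)$. Moreover $q(t,0)$ has the sign of $1-\alpha$. By \eqref{dual}, every nonnegative solution therefore satisfies
\begin{equation}\label{diffineq}
\frac d{dt}\int q\phi\le\lambda(\vartheta+C\sigma^2)\int q\phi\quad(\alpha=\tfrac12),\qquad
\frac d{dt}\int q\phi\ge\lambda(\vartheta-C\sigma^2)\int q\phi\quad(\alpha=2).
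\end{equation}

\emph{Upper bound.} For $\alpha=\frac12$ we have $E\le\frac12U_\eps^{-2}$ and $p<t^{-2m}$, and $E\to0$ away from the wall. Hence $c_z\le q\le\eps^{-2}$. Lemma \ref{lem-crude} gives $\|\phi(t_1)\|_{L^1}\le e^{CD}$. By \eqref{diffineq},
$$\log F\le\int_{t_1}^1\lambda(1-\sigma/16)\,dt+CD+o(\Phi).$$

\emph{Lower bound.} Let $l=\delta(t_1)/\sigma_0$. As $N\phi\ge0$ and $U\le ay$, comparison on $[0,l]$ gives
$$\phi(t_1,y)\ge cl\sin\frac{\pi y}l\,\exp\Bigl(-\frac{\pi^2t_1}{l^2}-\zeta l\int_0^{t_1}a\,dt\Bigr)\ge cl\,e^{-CD}\sin\frac{\pi y}l .$$
Take $\alpha=2$. Then $q(t_1)\ge1$ on $[l/3,2l/3]$, if $\sigma_0$ is small. We apply \eqref{diffineq} to the smaller solution issued at time $t_1$ from $\phi(t_1)\mathbf 1_{[l/3,2l/3]}$. Since $p>t^{-2m}$, we have $q(1,y)\le C_z\eps^{-2}e^{-y}$. Hence
$$\log F\ge\int_{t_1}^1\lambda(1-9\sigma)\,dt-CD-o(\Phi).$$
The lemma follows from \eqref{sizes}.
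\end{proof}

Thus $H_\Phi$ is asymptotically negative on the real axis, but vanishes faster than linearly at $0$. By the mechanism of Hopf's lemma, it must be positive somewhere on the imaginary axis.

\begin{proof}[Proof of Theorem \ref{th-low}]
By \eqref{phys}, it suffices to find a compact set of $\xi>0$ on which $\limsup_{\Phi\to\infty}\max H_\Phi(i\xi)>0$. Assume that there is none.

Let $Q=\{|z|\ge\Phi^{-1/4},\ 0\le\arg z\le\pi/2\}$. On $Q$ we have $|k|\le1$. The bound $|F|\le e^{C|\zeta|}$, Lemma \ref{lem-crude} and Theorem \ref{th-up} give, respectively,
\begin{equation}\label{rough}
H_\Phi(z)\le C\Phi^{1/2}|z|,\qquad H_\Phi(z)\le C(z^{-1}+z^{2/3})\ \ (z>0),\qquad H_\Phi(i\xi)\le C\xi^{3/2}.
\end{equation}
On the arc $|z|=\Phi^{-1/4}$, the first bound equals $C/|z|$. With $\varphi=\pi/2-\arg z$, consider the harmonic functions
$$P_1=-c|z|^{3/2}\sin\tfrac32\varphi+C_1|z|^{7/4}\sin\tfrac74\varphi,\qquad
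P_2=(|z|^{7/4}+|z|^{-7/4})\cos\tfrac74(\varphi-\tfrac\pi4).$$
Here $c$ comes from Lemma \ref{lem-two}, and $C_1$ is so large that $P_1\ge H_\Phi$ for real $z\ge z_*$. The cosine is bounded below on $Q$.

Fix $\eta>0$. For large $\Phi$, we have $H_\Phi\le P_1+\eta P_2$ on $\partial Q$ and near infinity. Indeed, this follows from \eqref{rough} when $|z|$ is small or large, and from Lemma \ref{lem-two} and our assumption in between. By the maximum principle it holds in $Q$. Hence $H_\Phi\le P_1+o(1)$, locally uniformly. By symmetry, there are $c_1,z_1>0$ such that
$$H_\Phi(z)\le-c_1|z|^{1/2}\Re z+o(1)\qquad\hbox{locally uniformly for } 0<|z|\le z_1,\ \Re z\ge0 .$$
Let $0<z_0<z_1/2$. The maximum principle in the half annulus $z_0\le|z|\le z_1$ now gives
$$H_\Phi(z)\le-c_1z_1^{1/2}\,\Re(z-z_0^2/z)+o(1).$$
In particular $H_\Phi(2z_0)\le-c_1z_1^{1/2}z_0+o(1)$. For small $z_0$, this contradicts the lower bound of Lemma \ref{lem-two}.
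\end{proof}

\section{Approximate solutions}\label{sec-app}

\subsection{Formal construction}

The Prandtl equation may have no solution with our data. We use instead the classical short time expansion, which goes back to Blasius \cite{Bla}.

\begin{lemma}\label{lem-app}
Let $u_\ini\in X_m$ and $J\ge1$. There is a divergence free field $u_\app$, equal to $u_\ini$ at $t=0$ and vanishing on $\partial\Omega$ for $t>0$, which solves \eqref{NS} up to a force $\cE$ with $|\cE|\le Ct^J$ for $t,\nu\le1$. In scaled variables, with the cutoff $\chi_0$ understood,
\begin{equation}\label{uapp}
u_\app=u^0+RV(s)\bigl(U(t,d)-t^m\bigr)\tau+O(RT)_{W^{1,\infty}},
\end{equation}
where $\nabla u^0=O(T)$ and, in the collar, $u^0=Rt^mV\tau+O(T(R+d))$.
\end{lemma}

\begin{proof}
Put $\delta=\sqrt{\nu t}$. We look for a formal series
\begin{equation}\label{series}
\sum_{i,j\ge0}t^i\delta^j\Bigl(a_{ij}(x)+\delta\nabla^\perp\bigl[\chi_0(d)B_{ij}(s,d/\delta)\bigr]\Bigr),\qquad a_{00}=u_\ini ,
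\end{equation}
where $\nabla^\perp=(\partial_2,-\partial_1)$ and the $B_{ij}(s,\eta)$ are smooth and rapidly decreasing in $\eta$. We multiply \eqref{NS} by $t$. The operator $t\partial_t$ acts on $t^i\delta^j$ by the factor $i+j/2$. The convective term carries a factor $t$, and the viscous term a factor $\delta^2$.

We argue by induction on $i+j$. For $(i,j)\ne(0,0)$, the outer term solves
$$(i+j/2)a_{ij}+\nabla p_{ij}=\hbox{known terms},\qquad \nabla\cdot a_{ij}=0,\qquad a_{ij}\cdot n=\partial_sB_{i,j-1}(s,0),$$
with $B_{i,-1}=0$. This is a solvable Neumann problem for $p_{ij}$.

For the inner term we take the curl, and expand all smooth coefficients in $d=\delta\eta$. The stream function is $O(\delta)$ in the layer, so convection raises $i$ without lowering $j$. After one integration in $\eta$, the function $b=\partial_\eta B_{ij}$ must solve
$$(i+j/2)b-\tfrac12\eta\,\partial_\eta b-\partial_\eta^2b=f,\qquad b|_{\eta=0}=-a_{ij}\cdot\tau,$$
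where $f$ is known and rapidly decreasing. Extend $f$ to a Schwartz function on $\RR$. Then
$\int_0^1e^{(1-r)\partial_\eta^2}[r^{i+j/2-1}f(\cdot/\sqrt r)]\,dr$ is a Schwartz solution. We adjust its boundary value with the $(2i+j)$-th iterated integral of $\operatorname{erfc}(\eta/2)$, which solves the homogeneous equation.

We keep the terms with $i+j\le J_1=2J+1$. When $i+j=J_1$ we replace $B_{ij}$ by $B_{ij}-B_{ij}(s,0)$, so that the boundary condition holds exactly. The outer residual is $O(t^{-1}(t+\delta)^{J_1+1})=O(t^J)$. The inner residual is supported in the collar, and its curl obeys the same bound in $L^\infty_sL^1_d$. Integrating in $d$, we see that it is $O(t^J)$ up to a gradient.

Finally, $\sum t^ia_{i0}$ is a Taylor polynomial of $u^0$. We have $B_{i0}=0$ for $i<m$, and $t^m\partial_\eta B_{m0}=V(U-t^m)$. In scaled variables all other terms are $O(RT)$ in $W^{1,\infty}$, by \eqref{scal}.
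\end{proof}

\subsection{Estimates}

From now on we use scaled variables. For $\iota\in\{0,1\}$, let
$$L_\iota w=\partial_tw-\Delta w+u_\app\cdot\nabla w+\iota\,w\cdot\nabla u_\app .$$
Thus $L_1$ is the linearized operator. Unless stated otherwise, velocity fields are divergence free and vanish on the wall.

\begin{prop}\label{pr-lin}
There are absolute powers $\Lambda$ and $A$ of $R$ such that, in the regime \eqref{regime}, the solution of $L_\iota w+\nabla p=f$, $w(0)=0$, satisfies
$$\|w\|_{\iota,t}\le A\sup_\mu\|e^{-\iota\Gamma}\mu f\|_{L^2(0,t;L^2)},\qquad t\le1.$$
\end{prop}

\begin{proof}
By causality we may take $t=1$. Fix $\mu$, and write $[f]=\|e^{-\iota\Gamma}\mu f\|_{L^2L^2}$. We construct, linearly in $f$, a field which obeys the desired bound for this $\mu$ and solves the equation up to an error of size $[f]/2$. Iteration then proves the result. We shall use that an inequality $\int_0^tX\le\int_0^tY$, valid for all $t$, persists when a decreasing weight is inserted.

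\emph{Step 1: the flat problem.} For $|v|\le R$, consider in the half plane
\begin{equation}\label{flat}
\partial_tw-\Delta w+vU\partial_xw+\iota vU'w_2e_1+\nabla p=f,\qquad w(0)=0.
\end{equation}
Then
\begin{equation}\label{flatest}
\|e^{-\iota\Gamma}w\|_{L^\infty H^1\cap L^2H^2}+\|e^{-\iota\Gamma}\partial_tw\|_{L^2L^2}\lesssim\|e^{-\iota\Gamma}f\|_{L^2L^2},
\end{equation}
and the same holds for each Fourier mode in $x$. Indeed, the bound in $L^\infty L^2$ follows from Theorem \ref{th-up} and Duhamel's formula if $\iota=1$, and from the energy identity if $\iota=0$. Since $yU'$ is bounded, Hardy's inequality bounds the two terms containing $v$ by $CR\|\nabla w\|_{L^2}$. The $L^2$ maximal regularity of the Stokes system and interpolation then give \eqref{flatest}.

Suppose that $f$ is supported in $y\le R$, and write $w=\nabla^\perp\psi$ with $\psi|_{y=0}=0$. Lemma \ref{lem-press} and \eqref{flatest} give
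\begin{equation}\label{flatp}
\|e^{-\iota\Gamma}(p,\psi,\partial_t\psi)\|_{L^2L^2(y\le2\Lambda)}\lesssim\Lambda^{1/2}\|e^{-\iota\Gamma}f\|_{L^2L^2}.
\end{equation}

\emph{Step 2: a free slip problem.} Solve
$$\partial_t\tilde w-\Delta\tilde w+u^0\cdot\nabla\tilde w+\sum_i\tilde w_i\nabla u^0_i+\nabla\tilde p=f,\qquad \tilde w(0)=0,$$
with $\tilde w\cdot n=\tilde\omega=0$ on the wall, where $\tilde\omega$ is the vorticity. Then
$(\partial_t+u^0\cdot\nabla-\Delta)\tilde\omega=\operatorname{curl}f$. Multiplying by $\mu^2\tilde\omega$ and using \eqref{mu}, we bound $\mu\tilde\omega$ in $L^\infty L^2\cap L^2H^1$ by $C\|\mu f\|_{L^2L^2}$.

The fields $\Delta\tilde w$ and $u^0\cdot\nabla\tilde w-\tilde w\cdot\nabla u^0$ are divergence free and tangent to the wall. By \eqref{leray}, therefore, $\|\mu\nabla\tilde p\|_{L^2}\le C\|\mu f\|_{L^2}+C\|\mu\tilde w\|_{L^2}$. We multiply the equation by $\mu^2\tilde w$, treating $\Delta\tilde w=\nabla^\perp\tilde\omega$ as a source. Together with elliptic regularity on unit balls, this gives
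$$\|e^{-\iota\Gamma}\mu\tilde w\|_{L^\infty H^1\cap L^2H^2}\le C[f],\qquad [\mathbf 1_{d\le1}\partial_t\tilde w]\le CR[f].$$

Let $\tilde\psi$ be the stream function of $\tilde w$ in the collar, vanishing on the wall. Let $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$. The field $w^a=\tilde w-\nabla^\perp(\chi(d)\tilde\psi)$ vanishes for $d\le1/2$. For $d\ge1/2$ we have $U'+|U-t^m|\le Ce^{-d}$. By \eqref{uapp},
$$L_\iota w^a+\nabla\tilde p=f-f^a+e^a,\qquad [f^a]\le CR[f],\qquad [e^a]\le CR(T+e^{-R})[f],$$
where $f^a$ is supported in $d\le R$.

\emph{Step 3: patching.} Cover $\{d\le\Lambda\}$ by boxes contained in $\{d\le2\Lambda\}$, of size comparable to $\Lambda$ and with bounded overlap. Choose $\chi_j$ supported in these boxes, with $\sum\chi_j^2=1$ for $d\le\Lambda$ and $|\nabla^i\chi_j|\le C_i\Lambda^{-i}$. By \eqref{mu}, $\mu$ is comparable to a constant on each box, for $0\le t\le1$.

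On the $j$-th box, centered at $s_j$, we use the coordinates $(x,y)=((s-s_j)/\ell,d)$ and the frame $(\tau,n)$. Let $(\psi_j,p_j)$ solve \eqref{flat} with $v=RV(s_j)$ and source $\chi_jf^a$. Set
$$w^b=\sum_j\nabla^\perp(\chi_j\psi_j),\qquad p^b=\sum_j\chi_jp_j .$$
The error $L_\iota w^b+\nabla p^b-f^a$ consists of two kinds of terms. In the first kind, a derivative falls on $\chi_j$. By \eqref{flatest} and \eqref{flatp}, their total size is $\lesssim\Lambda^{-1/2}[f^a]$, with an exponent of $R$ independent of $\Lambda$. The second kind comes from the curvature and from the freezing of $u_\app$. By \eqref{uapp}, the coefficients of these terms are $O(T^{1/2})$, with an additional factor $1+1/y$ in front of the velocity itself. By Hardy's inequality their size is $O(T^{1/4})[f^a]$.

Hence $w^a+w^b$ is the required field, if $\Lambda$ is a large enough absolute power of $R$.
\end{proof}

\subsection{The remainder}

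\begin{lemma}\label{lem-rem}
Let $J$ be large in terms of $M$. Suppose that
\begin{equation}\label{eqW}
L_1W+W\cdot\nabla W+\nabla P=0\quad\hbox{on }[0,t],\qquad \|W\|_{0,t}\le A^{-2}.
\end{equation}
Then the Navier--Stokes solution with datum $u_\app(0)+W(0)$ equals $u_\app+W+r$ on $[0,t]$, with $\|r\|_{0,t}\le T^{J/2}$.
\end{lemma}

\begin{proof}
We solve $L_1r+\nabla p=-\cE-W\cdot\nabla r-r\cdot\nabla W-r\cdot\nabla r$ with $r(0)=0$. The scaled force $\cE$ is $O(T^{J-4})$ in $L^2L^2$. By Proposition \ref{pr-lin} and \eqref{bil},
$$\|r\|_{1,t}\le CA\bigl(T^{J-4}+A^{-2}\|r\|_{1,t}+T^{-KM}\|r\|_{1,t}^2\bigr),$$
and differences are estimated in the same way. The contraction principle gives $\|r\|_{1,t}\le T^{J-5}$, hence $\|r\|_{0,t}\le CT^{J-5-KM}$. We conclude by the uniqueness of Leray solutions in dimension two.
\end{proof}

\subsection{Proof of Theorem \ref{th-val}}

Take $T=MT_\nu$. By \eqref{scal}, $\sqrt R$ is a multiple of $|\log\nu|$, so \eqref{regime} holds with another constant $M$. We apply Lemma \ref{lem-rem} with $W=0$ and $t=1$.

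In the original variables, $r$ solves the Stokes system with zero datum. By the inequalities of Sobolev and Hardy, its source is $O(T^{J/2-C})$ in $L^2L^4$, with $C$ independent of $J$. The Stokes semigroup is bounded and analytic on $L^4$ \cite{Giga}, so it maps $L^4$ to $L^\infty$ with norm $C(\nu t)^{-1/4}$. Thus $\|r\|_{L^\infty}\le T^{m+1}$ if $J$ is large. The error $O(RT)$ in \eqref{uapp} becomes $O(T^{m+1})$ in the original variables. \qed

\section{Nonlinear instability}\label{sec-nl}

We now assume that $\max|V|=1$. We fix $M\ge1$, and then $J$ as in Lemma \ref{lem-rem}. The numbers $R$ and $k$ are those of Theorem \ref{th-low}, and $T_R=e^{-\sqrt R/M}$. We first transfer the linear growth to the domain. The corrections due to curvature and to the variation of $V$ might be amplified more than the main term. We only show that they cannot cancel it for all $T$.

\begin{lemma}\label{lem-seed}
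For large $R$, there exist $T\in[T_R,2T_R]$ and a real smooth velocity field $w_\ini$, supported in $d\le T^{-1/2}$ and satisfying $|\nabla^jw_\ini|\le C_je^{-kd}$ for all $j$, with the following property. The solution of $L_1w+\nabla p=0$, $w(0)=w_\ini$, satisfies $\|w\|_{0,1}\ge e^{c_0\sqrt R/2}$.
\end{lemma}

\begin{proof}
Choose the origin of $s$ so that $|V(0)|=1$. We keep $R$ fixed, regard $T$ as a parameter, and write $y=d$. In divergence form, the vorticity equation is
$$\nabla\cdot\bigl(\nabla\partial_t\psi-\nabla\omega+\omega\,u_\app+\omega_\app\nabla^\perp\psi\bigr)=0,\qquad\omega=\Delta\psi .$$
We conjugate it by $e^{iks/\ell}$, insert \eqref{series} and $\ell=T^{m+1}/R$, and expand in $T$. This gives a series $\sum_{j\ge0}T^jL^{(j)}$ of differential operators in $(t,s,y)$ which do not depend on $T$. The first one is $L^{(0)}=\cL\Delta_k$, with $v=RV(s)$.

Call $\psi$ \emph{admissible} if $\psi=\psi'=0$ at $y=0$ and, for all $i,l$,
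$$\|e^{-\Gamma}(1+y)^l\partial_s^i\psi\|_{L^2_tH^3_y}+\|e^{-\Gamma}(1+y)^l\partial_s^i\partial_t\psi\|_{L^2_tH^1_y}\le R^{C_{i,l}}$$
uniformly in $s$. Admissible sources are defined in the same way, with the norm of $L^2_tH^{-1}_y$. The coefficients in the expansions of $u_\app$ and $y\,\omega_\app$ grow polynomially in $y$ and $R$, as do their $s$ derivatives. So each $L^{(j)}$ maps admissible functions to admissible sources.

Conversely, the solution of $L^{(0)}\psi=f$ with zero datum is admissible if $f$ is. For $i=l=0$ this is \eqref{flatest}, since $k\asymp R^{-1/4}$. The general case follows by induction, because the commutators with $(1+y)^l$ and $\partial_s^i$ involve only smaller values of $l$ and $i$.

We can thus solve $\sum_{i\le j}L^{(i)}\psi_{j-i}=0$ by admissible functions $\psi_j$. We take $\psi_0(0)=\chi_1(s)\psi_\ini(y)$, where $\chi_1$ is a cutoff equal to $1$ near $0$, and $\psi_j(0)=0$ for $j\ge1$. Set
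$$w^\sharp=\nabla^\perp\Bigl(\chi(T^{1/2}y)\,e^{iks/\ell}\sum_{j\le J'}T^j\psi_j\Bigr).$$
Up to a gradient, $e^{-\Gamma}L_1w^\sharp$ is $O(T^{J'-C})$ in $L^2L^2$, with $C$ independent of $J'$. Let $w$ be the exact solution with the same datum. If $J'$ is large in terms of $M$, Proposition \ref{pr-lin} gives $\|w-w^\sharp\|_{0,1}\le1$.

With $x=s/\ell$, consider
$$\mathcal F=\int_0^1\!\!\int_0^{T^{-1/2}}e^{-y-ikx}\,(w\cdot\tau+i\,w\cdot n)|_{t=1}\,dy\,dx,\qquad |\mathcal F|\le C\|w\|_{0,1}.$$
We replace $w$ by $w^\sharp$ and use Taylor's formula in $\ell$. This gives $\mathcal F=P_R(T)+O(1)$, where $P_R$ is a polynomial of degree at most $J'$. Its constant term is the integral in Theorem \ref{th-low}, or its conjugate if $V(0)=-1$. All norms on polynomials of degree at most $J'$ are equivalent, so
$$\max_{[T_R,2T_R]}|P_R|\ge c_{J'}|P_R(0)|\ge c_{J'}e^{c_0\sqrt R}.$$
We choose a maximizing $T$, and take for $w_\ini$ the real or the imaginary part of $w^\sharp(0)$.
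\end{proof}

We fix this $T$, and with it $\nu$. Note that $|\log\ell|\le C\sqrt R$. As in \cite{Gr}, we expand the solution in powers of the initial amplitude. We do not know that the linear term is the largest. Instead, we select a time at which a bounded number of terms control all the others.

\begin{lemma}\label{lem-nl}
There exist $t_*\le1$ and a real number $a$ with $|a|\le e^{-c_0\sqrt R/5}$ such that \eqref{eqW} has a solution on $[0,t_*]$ with $W(0)=aw_\ini$ and $\|W\|_{0,t_*}\gtrsim1$.
\end{lemma}

\begin{proof}
We look for $W=\sum_{l\ge1}a^lw^{(l)}$. Here $w^{(1)}$ is given by Lemma \ref{lem-seed} and, for $l\ge2$,
$$L_1w^{(l)}+\nabla p^{(l)}=-\sum_{0<q<l}w^{(q)}\cdot\nabla w^{(l-q)},\qquad w^{(l)}(0)=0.$$
For $1\le i\le I$, define $t_i$ by $\Gamma(t_i)=i$, and let $x_{l,i}=\|w^{(l)}\|_{0,t_i}$. By Proposition \ref{pr-lin} and \eqref{bil},
\begin{equation}\label{rec}
x_{l,i}\le CA\sum_{j\le i}e^{i-j}\sum_{0<q<l}x_{q,j}\,x_{l-q,j},\qquad l\ge2 .
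\end{equation}
Put $\theta=c_0/(5K)$ and $l_0=\lceil2/\theta\rceil$. Both are absolute, and $x_{1,I}\ge e^{2\theta I}$.

Let $\varrho_i=\max_{l\le l_0}x_{l,i}^{1/l}$. Choose $i_*$ which maximizes $e^{-\theta i}\varrho_i$, and set $\varrho=\varrho_{i_*}$, $t_*=t_{i_*}$. Then
$$\varrho\ge e^{\theta I},\qquad \varrho_i\le\varrho\,e^{-\theta(i_*-i)}\quad(i\le i_*).$$
Consider $y_l=\max_{i\le i_*}\varrho^{-l}e^{l\theta(i_*-i)}x_{l,i}$. For $l\le l_0$ we have $y_l\le1$. For $l>l_0$ we have $\sum_{j\le i}e^{(1-l\theta)(i-j)}\le2$, so \eqref{rec} gives $y_l\le CA\sum_qy_qy_{l-q}$. By comparison with the Catalan numbers, $y_l\le(CA)^{l-1}$ for all $l$.

Let $\eta=A^{-l_0-2}$. For $|a|\le\eta/\varrho$ the series converges, and
$$\|W\|_{0,t_*}\le2\eta\le A^{-2},\qquad \Bigl\|\sum_{l>l_0}a^lw^{(l)}\Bigr\|_{0,t_*}\le CA^{-2}\eta^{l_0}.$$
The rest of $W$ is a polynomial in $a$ of degree at most $l_0$. By the definition of $\varrho$, for some $l\le l_0$ its $l$-th coefficient has norm $\varrho^l$. The coefficients can be recovered from $l_0+1$ real values, by Lagrange interpolation. Hence this polynomial has norm at least $c\eta^{l_0}$ at some real $a$ with $|a|\le\eta/\varrho$. For this $a$, we get $\|W\|_{0,t_*}\ge c\eta^{l_0}/2$.
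\end{proof}

\begin{proof}[Proof of Theorem \ref{th-inst}]
Let $u=u_\app+W+r$ be the exact solution given by Lemmas \ref{lem-nl} and \ref{lem-rem}. We show that its normal velocity is large near the wall. By \eqref{uapp},
$$L_0W+\nabla P=-RVU'\,(W\cdot n)\,\tau-W\cdot\nabla W+O(RT)|W| .$$
We apply Proposition \ref{pr-lin} with $\iota=0$ to $W-aw_\ini$. The last two terms are absorbed, since $\|W\|_{0,t_*}\le A^{-2}$. By \eqref{muint}, the terms containing $w_\ini$ are $\lesssim|a|$, which is negligible. Hence
$$1\lesssim\|W\|_{0,t_*}\lesssim\sup_\mu\|\mu\,U'\,W\cdot n\|_{L^2(0,t_*;L^2)}.$$
The region $d\ge R$ contributes $O(e^{-R})$. For $d\le R$ we have $W\cdot n=u\cdot n-r\cdot n+O(RT)$, and the contribution of $r$ is negligible by Hardy's inequality. Since $U'\in L^2_{t,y}$, \eqref{muint} yields
$$\sup_{t\le t_*}\|u\cdot n\|_{L^\infty(d\le R)}\gtrsim1 .$$

We return to the original variables. By \eqref{scal} and the choice of $T$, we have $R\asymp|\log\nu|^2$ and $T\asymp T_\nu$, with constants depending on $M$. The strip $d\le R$ becomes $d\le T^{m+1}\le\sqrt\nu$, and the unit of velocity is $T^m/R$. Therefore $\cN^\nu(u_\ini^\nu,T)>T_\nu^m|\log\nu|^{-\kappa}$, with $\kappa$ absolute. The perturbation of the datum belongs to $X_1$, and its $C^N$ norm is at most
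$$C|a|\,\ell^{-N}\le CT^{c_0M/5-3N}.$$
As $\nu\ge T^4$, this is smaller than $\nu^N$ if $M$ is large in terms of $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-gen}]
Let $O_j$ be the set of $u_\ini\in X_m$ such that $\cN^\nu(u_\ini,M_\nu T_\nu)>T_\nu^m|\log\nu|^{-\kappa}$ for some $\nu<1/j$. The map $u_\ini\mapsto u^\nu(t)$ is continuous in $L^2$, and $L^\infty$ norms are lower semicontinuous on $L^2$. So $O_j$ is open. By Theorem \ref{th-inst}, its closure contains every datum with $V\not\equiv0$.

These data are dense. Indeed, $V$ is a linear or quadratic function of $u_\ini$, so it suffices to find one of them. This is clear for $m=0$. For $m=1$ we have $V=-\partial_sp^0$ at $t=0$, where
$$-\Delta p^0=\partial_i\partial_j(u_{\ini,i}\,u_{\ini,j}),\qquad\partial_np^0=0 .$$
If $V\equiv0$, then $p^0$ is constant on each component of $\partial\Omega$. Testing against $x_1^2-x_2^2$ then gives $\int u_{\ini,1}^2=\int u_{\ini,2}^2$, which fails for an elongated eddy with compact support.

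By Baire's theorem, $\bigcap_jO_j$ is a dense $G_\delta$ set.
\end{proof}

The same argument proves Theorem \ref{th-gen} in the closure of $X_m$ in any Sobolev space $H^q$, $q\ge0$.

\appendix
\section{Elliptic estimates}

The kernel of $G$ is $G_k(y,y')=(e^{-k|y-y'|}-e^{-k(y+y')})/2k$. It lies between $0$ and $y'e^{-k|y-y'|}$, so that
\begin{equation}\label{green1}
|G\omega|_*\le C\kk^{-1/2}\int y|\omega|\,dy .
\end{equation}
We also have
\begin{equation}\label{green2}
\|G_k(y,y')-y'e^{-ky}\|_{L^2_y}\le Cy'^{3/2}.
\end{equation}
By scaling it suffices to check this for $k=1$. For $y'\ge1$ both terms have norm $O(y')$. For $y'\le1$, the difference is $O(y')$ when $y\le y'$, and equals $(\sinh y'-y')e^{-y}$ when $y\ge y'$.

The next lemma solves the steady Rayleigh equation approximately.

\begin{lemma}\label{lem-ray}
Let $t\in[1,2]$, $k>0$ and $\eps>0$, and put $A_k=(\kk/k)^{1/2}$. There is a bounded function $h$ with $h(0)=0$ and
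$$|h|_*\le CA_k\eps^{-1/2},\qquad |\cT h-e^{-ky}|_*\le CA_k\eps^{1/2},\qquad
\bigl|\,|\Delta_kh|+(y+1/y)|h'|\,\bigr|_*\le C\eps^{-5/2}.$$
\end{lemma}

\begin{proof}
If $\kk\eps>1$, we take $h=0$. Otherwise let $h_0$ minimize $\int U_\eps^2(h_0'^2+k^2h_0^2)$ under the condition $h_0(0)=1/\eps$. Then $(U_\eps^2h_0')'=k^2U_\eps^2h_0$. Equivalently $-\Delta_k(U_\eps h_0)=\rho h_0$, that is,
$$(\cT+\eps)h_0=e^{-ky}.$$
Both $h_0$ and $Z=-U_\eps^2h_0'$ are positive and decreasing. The minimum equals $Z(0)/\eps$. The competitor $\eps^{-1}(1-y/\eps)_+$ shows that it is at most $C/\eps$, so $Z\le C$. Next,
$$Z(1)h_0(1)=\int_1^\infty U_\eps^2(h_0'^2+k^2h_0^2)\ge ck\,h_0(1)^2 .$$
Hence $h_0(1)\le\min(C/k,1/\eps)\le C(k\eps)^{-1/2}$. It follows that
$$|h_0'|\le CU_\eps^{-2},\qquad h_0\le CU_\eps^{-1}+C(k\eps)^{-1/2},\qquad |h_0|_*\le CA_k\eps^{-1/2}.$$
We set $h=(U/U_\eps)^2h_0$. Then $0\le h_0-h\le2\eps h_0/U_\eps$, and so $|\cT(h_0-h)|\le2\eps h_0+C\eps|h_0|_*$. This gives the first two bounds. From $\eps h_0\le1$ and $\Delta_kh_0=-2U'h_0'/U_\eps$ we get $|h'|\le CUU_\eps^{-3}$ and $|\Delta_kh|\le CU_\eps^{-3}$, which gives the third.
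\end{proof}

We turn to the pressure, first in the half plane.

\begin{lemma}\label{lem-press}
Let $w=\nabla^\perp\psi$ be a strong solution of \eqref{flat}, with $f$ supported in $y\le R$. Put $q=\partial_t\psi+vt^m\partial_x\psi-\Delta\psi$. For almost every $t\le1$, with a suitable normalization of $p$,
$$\sup_{y\ge0}\|(p,q)(\cdot,y)\|_{L^2_x}\le CR\bigl(\|f\|_{L^2}+\|w\|_{H^2}\bigr).$$
\end{lemma}

\begin{proof}
The equation reads $\nabla^\perp q+\nabla p=g$, where $g=f-v(U-t^m)\partial_xw-\iota vU'w_2e_1$. By Hardy's inequality, $\|(1+y)g\|_{L^2}\le CR(\|f\|_{L^2}+\|\nabla w\|_{L^2})$. Taking the Fourier transform in $x$,
$$(\partial_y\pm k)(\hat q\pm i\hat p)=\hat g_1\pm i\hat g_2 .$$
Let $k>0$; the other case is symmetric. We integrate the equation with the lower sign from infinity, and then the one with the upper sign from $0$. This gives $|\hat p|+|\hat q|\le C|\hat q(0)|+C\|\hat g\|_{L^1_y}$. Since $q=-\Delta\psi$ at $y=0$, the trace theorem concludes the proof.
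\end{proof}

Finally, let $\mathbb Q$ be the orthogonal projection on gradients in $L^2(\Omega/\ell)$. By the classical estimates on the Neumann function of $\Omega$, its kernel is bounded by $C|x-x'|^{-2}$ off the diagonal, uniformly in $\ell$. By Stein's theorem \cite{Stein}, an operator bounded on $L^2(\RR^2)$ with such a kernel is bounded on $L^2(|x-x_*|\,dx)$. So $\mathbb Q$ is bounded on $L^2((\Lambda+|x-x_*|)\,dx)$, and by duality
\begin{equation}\label{leray}
\|\mu\,\mathbb Qf\|_{L^2}\le C\|\mu f\|_{L^2},
\end{equation}
with $C$ depending only on $\Omega$.

\end{document}
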